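# Representation Growth and Base Change in Every Positive Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the degree of representation growth of a higher rank arithmetic group with the congruence subgroup property, over a global field of characteristic $p$, depends only on its absolute root system and on $p$. No prime is excluded. Hence Serre's conjecture implies the Larsen–Lubotzky conjecture in every characteristic. The main step is a base change inequality for the representation zeta functions of arbitrary formal groups over $\mathbb F_q[[t]]$. Its proof uses neither the orbit method nor resolution of singularities.

## 1. Introduction

Let $k$ be a global field and let $\mathbf G$ be a simply connected, absolutely almost simple $k$-group with absolute root system $\Phi$. Let $S$ be a finite set of places, containing the archimedean ones, with $\sum_{v\in S}\operatorname{rk}_{k_v}\mathbf G\ge2$. An $S$-arithmetic subgroup of $\mathbf G(k)$ has the *congruence subgroup property* (CSP) if its congruence kernel is finite. Serre conjectured that this holds whenever $\mathbf G$ is isotropic at the non-archimedean places in $S$.

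The representation zeta function of a group $\Gamma$ is
$$\zeta_\Gamma(s)=\sum_{\chi\in\operatorname{Irr}(\Gamma)}\chi(1)^{-s}.$$
Its abscissa of convergence $\alpha(\Gamma)$ is the degree of representation growth of $\Gamma$. Larsen and Lubotzky conjectured that all irreducible lattices in a given higher rank semisimple group have the same abscissa [12, Conjecture 1.5].

In characteristic $0$, Avni, Klopsch, Onn and Voll proved that $\alpha(\Gamma)$ depends only on $\Phi$ when $\Gamma$ has the CSP [2]. One ingredient is their theorem that the abscissa of a compact $p$-adic group does not decrease under extension of the base field [1, Theorem B]. These results rest on the Kirillov orbit method, brought into the subject by Jaikin-Zapirain [10], and on resolution of singularities and quantifier elimination.

These tools are not available over $\mathbb F_q((t))$ for general $q$, and progress there has come from explicit constructions of characters. Jaikin-Zapirain treated $\mathrm{SL}_2$ for odd $q$ [10]; see [12, Theorem 10.1] for the conjecture in type $A_1$. Shechter computed the zeta function of $\mathrm{SL}_1(D)$, where $D$ is a local division algebra of prime degree $\ell\ne p$ and $p$ is odd [19]. Onn, Prasad and Singla then proved the conjecture in type $A_2$, for $p>3$ and assuming the CSP [15]. They used Shechter's formula to show that the anisotropic places do not affect the abscissa. In this article we compare the local factors of all forms of all types without computing them.

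### 1.1. Statement of Main Results

Let $\mathbf G_\Phi$ be the split simply connected group of type $\Phi$. For a prime $p$ put
$$\alpha_{\Phi,p}=\inf\Big\{s\ge0\ \Big|\ \text{for each } m,\ \ \zeta_{\mathbf G_\Phi(\mathbb F_q[t]/t^m)}(s)=1+O(q^{-1})\text{ as } q=p^n\to\infty\Big\}.\tag{1.a}$$

**Theorem 1.** *Let $\Phi$ be an irreducible root system and $p$ any prime. Then $\alpha_{\Phi,p}$ is finite. Let $k,\mathbf G,S$ be as above, with $\operatorname{char}k=p$. Then every compact open subgroup of $\mathbf G(\mathbb A_k^S)$ has abscissa $\alpha_{\Phi,p}$, and so does every $S$-arithmetic subgroup of $\mathbf G(k)$ with the CSP.*

**Corollary.** *Let $H=\prod_j\mathbf H_j(F_j)$ have rank at least $2$, where the $\mathbf H_j$ are isotropic, absolutely almost simple groups over local fields of positive characteristic. Any two irreducible lattices in $H$ with the CSP have the same abscissa.*

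Together with [2], this reduces the Larsen–Lubotzky conjecture to Serre's conjecture in all characteristics. The CSP is known in many cases, in particular when $\mathbf G$ has $k$-rank at least $2$; see [17] and the survey [16].

The local result behind Theorem 1 is the following analogue of [1, Theorem B].

**Theorem 2.** *Let $F'/F$ be a finite separable extension of local fields of positive characteristic. Let $\mathbf G$ be a smooth connected $F$-group whose coadjoint representation has no non-zero fixed vector, for instance a simply connected semisimple group. If $P\subseteq\mathbf G(F)$ and $P'\subseteq\mathbf G(F')$ are compact open subgroups, then $\alpha(P)\le\alpha(P')<\infty$.*

We derive it from a uniform inequality which holds for all formal groups. For a $d$-dimensional formal group law $\mathcal G$ over $\mathfrak o=\mathbb F_q[[t]]$, let $\mathcal G(t^j\mathfrak o)$ be the set $(t^j\mathfrak o)^d$ with this law.

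**Theorem 3.** *Given $p,d,c_0$, $s\ge0$ and $\varepsilon>0$, there is an $m_0$ with the following property. Let $q$ be a power of $p$ and $\mathcal G$ a $d$-dimensional formal group law over $\mathfrak o=\mathbb F_q[[t]]$. Let $\mathfrak o'$ be the ring of integers of a separable extension of $\mathbb F_q((t))$ of degree $n$, whose different divides $t^{c_0}$. Then, for all $m\ge m_0$,*
$$\zeta_{\mathcal G(t\mathfrak o)/\mathcal G(t^m\mathfrak o)}(s)\ \le\ q^{\varepsilon m}\,\Big(\zeta_{\mathcal G(t\mathfrak o')/\mathcal G(t^{3m}\mathfrak o')}(s)\Big)^{1/n}.$$

### 1.2. Methods and Organization

**1.2.1. Analysis of Characters.** In [19], characters of level $m$ are obtained by extension and induction from the congruence subgroup of depth about $m/2$. We iterate this step, following the reduction process used for unipotent groups by Boyarchenko [4].

Since factors $q^{o(m)}$ may be ignored, we can work inside the congruence subgroup of depth $\delta m$, where boundedly many steps suffice. We show that the subgroups which occur are, up to small index, parametrized by polydiscs. Their linear characters are given by residues of polynomials, in the manner of the Schmid–Witt formula. Both descriptions can be carried over to a larger field.

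**1.2.2. Volumes.** We must also show that enough characters are obtained over the larger field. We count in an ultraproduct, as with Hrushovski's coarse dimension [8]. The volume near a point is expressed by an invariant $\omega$ which depends only on absolute values of polynomials. This invariant is a form of Temkin's Kähler seminorm [21]. Our use of $p$-bases to control it is related to Canton's treatment of log discrepancies [5].

**1.2.3. Further Research.** We do not decide whether $\alpha_{\Phi,p}$ is independent of $p$. The method loses a factor $q^{o(m)}$, so it gives no information on the rationality of the local factors.

**1.2.4. Organization.** Section 2 contains preliminaries. Section 3 proves the counting statement. Section 4 describes subgroups and their linear characters. Section 5 carries out the induction, first for large level and then for bounded level, and proves Theorem 3. Theorems 1 and 2 are proved in Section 6.

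### 1.3. Notation

The prime $p$ and the real number $s\ge0$ are fixed until Section 6. Characters of profinite groups are continuous. Linear characters are written additively, with values in $\mathbb R/\mathbb Z$. We write $(g,h)$ for the group commutator and $[\chi,\varphi]$ for the inner product of characters. The Jacobian determinant of an $n$-tuple $y$ of polynomials in $n$ variables is $J_y$. The absolute value of a tuple is the maximum of those of its entries.

The *level* of a character of $\mathcal G(t\mathfrak o)$, or of $\mathbf G(\mathbb F_q[[t]])$ for an $\mathbb F_q$-group $\mathbf G$, is the least $m$ such that it factors through reduction modulo $t^m$. We write $z_m(\mathbf G,q,s)$ for the sum of $\chi(1)^{-s}$ over the irreducible characters of $\mathbf G(\mathbb F_q[[t]])$ of level $m$.

## 2. Preliminaries

### 2.1. Clifford Theory

Let $P$ be a profinite group. All subgroups in this subsection are open. For a linear character $\lambda$ of $A\le P$ put
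$$Z_P(A,\lambda)=\sum_{\chi\in\operatorname{Irr}(P)}[\chi|_A,\lambda]\,\chi(1)^{-1-s}.$$
Suppose that $A\trianglelefteq H$ and that $\lambda$ is $H$-invariant. Let $\zeta_H(\lambda)$ be the sum of $\chi(1)^{-s}$ over the $\chi\in\operatorname{Irr}(H)$ lying above $\lambda$. If $B\le H$ and $(H,B)\subseteq A$, then $\lambda((h,b))$ is additive in $h$ and in $b$, and we put
$$B^\perp=\{h\in H\mid\lambda((h,B))=0\}.$$

**Lemma 2.1.** *In this situation the following hold.*

1. *If $H_1\le H$, $A_1\le A$ and $A_1\trianglelefteq H_1$, then $\zeta_H(\lambda)\le|H:H_1|\,\zeta_{H_1}(\lambda|_{A_1})$.*
2. *$Z_P(A,\lambda)\ge|P:H|^{-1-s}\zeta_H(\lambda)$, with equality if $H=P$.*
3. *If $A\le B\le P$, then $Z_P(A,\lambda)\ge\sum_\mu Z_P(B,\mu)$, where $\mu$ ranges over the linear extensions of $\lambda$ to $B$.*
4. *If $A\le B\trianglelefteq H$ and $(B,B)\subseteq\ker\lambda$, then $\zeta_H(\lambda)=\sum_\mu|H:H_\mu|^{-1-s}\zeta_{H_\mu}(\mu)$, where $H_\mu$ is the stabilizer of $\mu$.*
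5. *If $(H,H)\subseteq A$, then $|H^\perp:A|$ irreducible characters of $H$ lie above $\lambda$, each of degree $|H:H^\perp|^{1/2}$.*

*Proof.* For (1), at most $|H:H_1|$ irreducible characters of $H$ lie above a given $\theta\in\operatorname{Irr}(H_1)$, and their degrees are at least $\theta(1)$. For (2), write $\operatorname{Ind}_A^H\lambda=\sum\theta(1)\theta$ and note that the constituents of $\operatorname{Ind}_H^P\theta$ have degree at most $|P:H|\theta(1)$. Assertion (3) is Frobenius reciprocity, and (4) is the Clifford correspondence [9, Theorem 6.11]. In (5), $\lambda$ extends to $H^\perp$, and every extension is fully ramified in $H$. ∎

By (1) and (2), passing to a subgroup of index $I$ which contains $A$ changes $\zeta_H(\lambda)$ by a factor of at most $I^{1+s}$. In particular, the abscissa is a commensurability invariant.

### 2.2. The Limit Fields

Fix a non-principal ultrafilter on $\mathbb N$. Limits over $i$ are taken along it. Let $F_i=\mathbb F_{q_i}((t))$, and let $F_i'/F_i$ be separable of degree $n_i$, with different dividing $t^{c_0}$. Let $\mathfrak o_i$ and $\mathfrak o_i'$ be the rings of integers, put $q_i'=q_i^{n_i}$, and normalize valuations by $v(t)=1$. Let $m_i$ be positive integers such that every positive integer divides $m_i$ for all large $i$.

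Let $K$ be the ring of sequences $x=(x_i)\in\prod F_i$ for which
$$|x|:=\lim e^{-v(x_i)/m_i}<\infty,$$
modulo those with $|x|=0$. It is a complete non-archimedean field with value group $\mathbb R_{>0}$ and infinite residue field, and $|t|=1$. For $r\in\mathbb Q$ put $\pi^r=(t^{rm_i})$, so that $|\pi^r|=e^{-r}$. Let $\mathfrak m=\{|x|<1\}$, and let $\mathcal O$ be the image of $\prod\mathfrak o_i$. Then $\mathfrak m\subset\mathcal O\subset\{|x|\le1\}$.

For a sequence $z$ of non-negative real numbers put
$$\langle z\rangle=\lim z_i^{1/(m_i\log q_i)}.$$
In the same way, $F_i'$ and $q_i'$ define $K'\supseteq K$, together with $\mathfrak m'$, $\mathcal O'$ and a bracket $\langle\cdot\rangle$ for quantities defined over $K'$.

Every $x\in F_i'$ is uniquely of the form $\sum_{j<p}t^jx_j^p$. The projections onto the summands are polynomials in $t\,d/dt$, which lowers valuations by at most $c_0$. The same decomposition therefore exists in $K$ and in $K'$, and
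$$\Big|\sum_{0\le j<p}t^jx_j^p\Big|=\max_j|x_j|^p.\tag{2.a}$$
More generally $x=\sum_{j<p^l}t^jx_j^{p^l}$. We call $x^{(l)}=(x_j)_j$ the tuple of *components of depth $l$* of $x$. A subfield containing $t$ is *closed* if it contains the components of its elements.

A *series* is a tuple $\eta$ of formal power series, in finitely many variables, with bounded coefficients. The supremum of the absolute values of the coefficients is denoted by $\|\eta\|$. A series converges on $\mathfrak m^n$, and $\|\eta\|$ is the supremum of $|\eta|$ there.

### 2.3. Internal Sets and Embeddings

A subset $X\subseteq K^n$ is *internal* if it comes from sets $X_i\subseteq t^{-Cm_i}\mathfrak o_i^n$ which are unions of cosets of $t^{Cm_i}\mathfrak o_i^n$, for some constant $C$. Internal functions come from functions which are constant on such cosets. Internal groups, characters and sets of characters are defined in the same way. Their cardinalities, indices and zeta functions are sequences, to which we apply $\langle\cdot\rangle$.

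We put $\operatorname{vol}X=\langle\text{Haar measure of }X_i\rangle$. Thus $\operatorname{vol}(\pi^r\mathcal O)=e^{-r}$, and the volume of a finite union is the largest volume of its members. The bijection $x\mapsto x^{(l)}$ preserves volume.

We use three standard facts, over both $K$ and $K'$.

* *Saturation.* Countably many internal conditions can be satisfied simultaneously if any finitely many of them can.
* *Pigeonholing.* Consider an internal sum whose terms lie between $q_i^{-Cm_i}$ and $q_i^{Cm_i}$. Sorting the terms dyadically gives an internal set $X$ of indices on which $\langle\text{term}\rangle$ is a constant $w$, and such that $\langle\text{sum}\rangle=w\langle\#X\rangle$.
* *Change of variables.* Let $y\in K[X]^n$ and suppose that $0<a\le|J_y|\le b$ on an internal set $U$. Then $y(U)$ is internal by Hensel's lemma, and the fibres of $y$ in $U$ have bounded size by Bézout's theorem. Hence
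$$a\operatorname{vol}U\le\operatorname{vol}y(U)\le b\operatorname{vol}U.\tag{2.b}$$

Fix a countable closed subfield $E_0\subseteq K$ containing all the $\pi^r$. Subfields are always assumed to contain $E_0$. An *embedding* is an isometric homomorphism $\sigma$ from a countable subfield of $K$ to $K'$ which is the inclusion on $E_0$. Embeddings act on polynomials and series through their coefficients.

A statement holds *for all large $\sigma$* if there is a countable field such that the statement holds for every embedding whose domain contains that field. Countably many such statements then hold simultaneously for all large $\sigma$.

## 3. Volumes

The aim of this section is the following proposition. It says that a generic point of a large set, together with any countable amount of data attached to it, has many images in $K'$.

**Proposition 3.1.** *Let $X\subseteq K^n$ be a non-empty internal set and $E$ a countable subfield. There is a point $a\in X$ such that, for every countable field $L\supseteq E(a)$, the following holds for all large $\sigma$. If an internal set $X'\subseteq K'^n$ contains $\tau(a)$ for every embedding $\tau$ of $L$ which agrees with $\sigma$ on $E$, then $\operatorname{vol}X'\ge\operatorname{vol}X$.*

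For an $n$-tuple $a$ in a valued extension of a field $E$, define
$$\omega(a/E)=\inf\left\{\frac{|y_1(a)\cdots y_n(a)|}{|J_y(a)|}\ \middle|\ y\in E[X]^n,\ J_y(a)\ne0\right\}.\tag{3.a}$$

**Lemma 3.2.** *Let $E$ be closed, and let $a$ lie in a valued extension of $E$ which satisfies (2.a). Suppose that $\omega=\omega(a/E)>0$. Then the entries of $a$ are algebraically independent over $E$.*

*Moreover, let $\rho>1$, and choose $y$ so that the quotient in (3.a) is at most $\rho\omega$. Then the Hasse derivatives $D^\beta$ of $E(a)/E$ with respect to $y$ satisfy*
$$|y^\beta D^\beta g|\le\rho^{np|\beta|}\,|g|\qquad(g\in E(a)).$$

*Proof.* Suppose that $Q(a)=0$, with $Q\ne0$ of least degree. Taking $y=(X_1,\dots,Q,\dots,X_n)$ in (3.a) shows that all partial derivatives of $Q$ vanish at $a$, and hence identically. Since $E$ is closed, $Q=\sum_j t^jQ_j^p$. By (2.a), all the $Q_j(a)$ vanish, a contradiction.

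Put $\theta_j=y_j\,\partial/\partial y_j$. For a polynomial $g$, the derivative $\partial g/\partial y_j$ is the Jacobian of $(y_1,\dots,g,\dots,y_n)$ divided by $J_y$. Thus (3.a) gives $|\theta_jg|\le\rho|g|$. By taking logarithmic derivatives, this bound extends to all $g\in E(a)$.

As $y$ is a separating transcendence basis, we can write
$$g=\sum t^jy^\alpha g_{j\alpha}^p,\qquad 0\le j,\alpha_1,\dots,\alpha_n<p.$$
The part with a given $\alpha$ is extracted by the operator $\prod_i(1-(\theta_i-\alpha_i)^{p-1})$. By (2.a), every term therefore has absolute value at most $\rho^{n(p-1)}|g|$. Iterating, we write $g$ as a sum of terms $t^jy^\alpha h^{p^k}$, each of absolute value at most $\rho^{n(p^k-1)}|g|$.

For $\beta\ne0$, choose $k$ with $|\beta|<p^k\le p|\beta|$. The operator $y^\beta D^\beta$ multiplies such a term by $\binom\alpha\beta$, which proves the estimate. ∎

Suppose now that $a\in K^n$. Choose $u\in K$ with $|u|=\rho^{-np}$, and form the Taylor series $\eta(T)=\sum_\beta(y^\beta D^\beta a)\,(uT)^\beta$. By the lemma, for all $g\in E[X]$,
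$$\eta(0)=a,\qquad\|g\circ\eta\|\le|g(a)|,\qquad y_j(\eta(T))=y_j(a)(1+uT_j).\tag{3.b}$$
In particular $|g\circ\eta|=|g(a)|$ on $\mathfrak m^n$, and $|\det\eta'(0)|\ge|u|^n\omega$.

An *$E$-neighbourhood* of $a$ is a set $U$ defined by finitely many conditions, each of one of the forms
$$g(x)\in\pi^r\mathcal O\ \text{ with }|g(a)|<e^{-r},\qquad g(x)\notin\pi^r\mathcal O\ \text{ with }|g(a)|>e^{-r},$$
where $g\in E[X]$. We require that the conditions include a bound on each coordinate. Applying $\sigma$ to the conditions defines $\sigma U\subseteq K'^n$.

**Lemma 3.3.** *If $E$ is closed, then $\omega(a/E)$ is the infimum of the volumes of the $E$-neighbourhoods of $a$. This holds both in $K$ and in $K'$.*

*Proof.* Given $y$, choose a neighbourhood on which the $|y_j|$ and $|J_y|$ are close to their values at $a$. By (2.b), its volume exceeds the quotient in (3.a) by arbitrarily little.

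Conversely, let $\omega>0$, let $y$ be as in Lemma 3.2, and let $U$ be a neighbourhood. Shrink $U$ so that $\rho^{-1}\le|J_y/J_y(a)|\le\rho$ on it. By (3.b), $U$ contains $\eta(\mathfrak m^n)$. So $y(U)$ contains an open polydisc with radii $|uy_j(a)|$, and (2.b) gives $\operatorname{vol}U\ge\rho^{-1}|u|^n\omega$. Let $\rho\to1$. ∎

By saturation, a non-empty internal set $X$ is not covered by countably many internal sets of smaller volume. Hence, for countable closed $E$,
$$\text{there is a point }a\in X\text{ with }\omega(a/E)\ge\operatorname{vol}X>0.\tag{3.c}$$

*Proof of Proposition 3.1.* We may assume that $E$ is closed. Consider a bounded set $V\subseteq K^{np^l+n'}$ defined by finitely many conditions over $E$ as above, and a rational number $r$. Let $S(V,r)$ be the internal set of those $x\in K^n$ for which the fibre of $V$ over $x^{(l)}$ has measure at least $q_i^{-rm_i}$. There are countably many such sets. Choose $a\in X$ outside all those of volume less than $\operatorname{vol}X$.

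The field $E_a=\bigcup_lE(a^{(l)})$ is countable and closed. Let $b\in K^{n'}$ satisfy $w:=\omega(b/E_a)>0$, and let $V$ be an $E$-neighbourhood of $(a^{(l)},b)$. By Lemma 3.3, $a\in S(V,r)$ whenever $e^{-r}<w$. The choice of $a$ and Fubini's theorem give $\operatorname{vol}V\ge w\operatorname{vol}X$. Therefore
$$\omega\big((a^{(l)},b)/E\big)\ge w\operatorname{vol}X.\tag{3.d}$$

Now let $b$ be a finite tuple from $L$ and let $U$ be an $E$-neighbourhood of $(a,b)$. We claim that, for all large $\sigma$, the projection of $\sigma U$ to $K'^n$ has volume at least $\operatorname{vol}X$.

By (3.c) we may move $b$ inside a small ball, keeping $U$ a neighbourhood, so that $w=\omega(b/E_a)>0$. Let $\rho>1$, and choose $z\in E_a[Y]^{n'}$ whose quotient (3.a) at $b$ is less than $\rho w$. After clearing denominators, the coefficients of $z$ are polynomials over $E$ in some $a^{(l)}$.

Add to the conditions of $U$ sufficiently tight conditions on the $z_j$ and on their Jacobian with respect to $Y$. By (2.b), this gives an $E$-neighbourhood $V$ of $(a^{(l)},b)$ such that every fibre of $\sigma V$ has volume at most $\rho w$.

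On the other hand, isometric embeddings preserve $\omega$. Lemma 3.3 in $K'$ and (3.d) thus give $\operatorname{vol}\sigma V\ge w\operatorname{vol}X$ for all large $\sigma$. So the projection has volume at least $\rho^{-1}\operatorname{vol}X$, and the claim follows.

There are countably many pairs $(b,U)$, so for all large $\sigma$ the claim holds for all of them. Suppose that $\operatorname{vol}X'<\operatorname{vol}X$, and enumerate $L$ as $b_1,b_2,\dots$. By saturation there is a point $(a',b_1',b_2',\dots)$ which lies in all the $\sigma U$ and has $a'\notin X'$. Then $|\sigma g(a',b')|=|g(a,b)|$ for every polynomial $g$ over $E$. Hence $b_j\mapsto b_j'$ is an embedding which agrees with $\sigma$ on $E$ and sends $a$ outside $X'$. This is a contradiction. ∎

## 4. Subgroups and Their Linear Characters

In this section we describe linear characters by polynomials and subgroups by series. We then show how embeddings act on both.

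### 4.1. Phases

Let $L$ be a field with $p$-basis $t$. Let $C_k(L)$ be the subring of the Witt ring $W_k(L)$ generated by $[t]$ and $W_k(L^{p^{k-1}})$. Recall that $C(L)=\varprojlim C_k(L)$ is a complete discrete valuation ring with uniformizer $p$ and residue field $L$, and that $C_k=C/p^k$; see [3, §2] and [18].

The Witt vector Frobenius $\phi$ preserves $C$, and $C=\bigoplus_{j<p}[t]^j\phi(C)$. Define $\Psi\big(\sum_j[t]^j\phi(w_j)\big)=w_0$. Put $\Lambda(L)=C[1/p]/C$, and identify the $p$-torsion of $\Lambda(L)$ with $L$.

For $L=K$ or $K'$, the formula $|w|=\max_j|w_j|^{p^{-j}}$ in Witt coordinates defines an ultrametric, submultiplicative norm on $C_k$. It induces a norm on $\Lambda$ by $|p^{-k}w|=|w|$. An element $x\in L$ with $x^{(k-1)}=(x_j)$ has the lift $\tilde x=\sum_j[t]^j[x_j]^{p^{k-1}}\in C_k$, and $|\tilde x|=|x|$.

We have $C_k(F_i)=W_k(\mathbb F_{q_i})((t))$. Define $\psi\big(p^{-k}\sum c_jt^j\big)=p^{-k}\operatorname{Tr}(c_0)\in\mathbb Q/\mathbb Z$. On $\Lambda(F_i')$, compose $\psi$ with the trace of the étale extension $C_k(F_i')/C_k(F_i)$. This trace is a sum of Galois conjugates, so it commutes with $\Psi$ and does not increase norms. In the limit we obtain characters $\psi$ of $\Lambda(K)$ and $\Lambda(K')$ such that
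$$\psi\circ\Psi=\psi,\qquad\psi(\beta)=0\ \text{ if }|\beta|<1,\qquad\psi(b\,\mathfrak m)\ne0\ \text{ if }b\in L,\ |b|>1.\tag{4.a}$$
For $K'$, the last property uses the bound on the different. Every internal additive character of $\pi^r\mathcal O^n$ has the form $x\mapsto\psi(\xi\cdot x)$.

**Definition.** A *phase* is a polynomial $f=\sum_{\alpha\ne0}\beta_\alpha X^\alpha$ with coefficients in $\Lambda$ such that $p\,df=0$. Equivalently, $p^{1+\nu(\alpha)}\beta_\alpha=0$, where $p^{\nu(\alpha)}$ is the largest power of $p$ dividing all entries of $\alpha$. We put $e_f(x)=\psi(f(\tilde x))$, which does not depend on the lift of $x$.

The phase is *reduced* if $\beta_\alpha=p^{-1-\nu(\alpha)}\tilde b_\alpha$ with $b_\alpha\in L$. In that case $\|f\|:=\max|b_\alpha|$ equals the norm of $df$, which has coefficients in $L$.

Since $\tilde x^{p\alpha}\equiv\phi(\tilde x)^\alpha\pmod{p^{1+\nu(\alpha)}}$, the phases $\beta X^{p\alpha}$ and $\Psi(\beta)X^\alpha$ define the same function whenever $p^{1+\nu(\alpha)}\beta=0$. Using this relation from the top degree downwards, we turn any phase $f$ into a reduced phase $f^{\rm red}$ which defines the same function. If $\deg f\le j$, this does not change the differential of the part of degree $j$.

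Reduction commutes with all large $\sigma$. Moreover, the coefficients $b_\alpha$ of $f^{\rm red}$ are polynomials in the components of the Witt coordinates of the $\beta_\alpha$. Indeed, lifting, the ring operations and division by $p$ are given by such polynomials. So is $\Psi$, by induction on $k$, since $w=\sum_j[t]^j\phi(\tilde x_j)+pw'$ implies $\Psi w=\tilde x_0+p\Psi w'$.

**Lemma 4.1.** *Let $f$ be a reduced phase over $K$ or $K'$. Then $e_f$ vanishes on the open unit polydisc if and only if $\|f\|\le1$.*

*Proof.* The condition is sufficient by (4.a). Suppose that $M=\|f\|>1$. Choose $x\in\mathfrak m^n$ and $j$ with $|\partial_jf(x)|>M^{1/2}$. Add to $x_j$ an element $h$ with $|h|<M^{-1/2}$. The terms of order at least $2$ in $\tilde h$ have norm less than $1$, so $e_f(x)$ changes by $\psi(\partial_jf(x)h)$. By (4.a), this is non-zero for some such $h$. ∎

Let $\eta$ be a series with $\eta(0)=0$, and let $r>0$. On $\pi^r\mathfrak m^n$ we have $e_f\circ\eta=e_g$, where $g$ is obtained by substituting into $f$ a lift of a sufficiently long truncation of $\eta$. Likewise $e_{\sigma f}\circ\sigma\eta=e_{\sigma g}$. Applying Lemma 4.1 after rescaling, and letting $r\to0$, we obtain the following.

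**Corollary 4.2.** *Let the $f_j$ be phases and the $\eta_j$ series vanishing at $0$. If $\sum_je_{f_j}\circ\eta_j=0$ on $\mathfrak m^n$, then $\sum_je_{\sigma f_j}\circ\sigma\eta_j=0$ on $\mathfrak m'^n$ for all large $\sigma$.*

The next lemma is modelled on Lazard's lemma on symmetric cocycles [13].

**Lemma 4.3.** *Let $\varphi$ be an internal function on $\mathcal O^n$ such that $\varphi(x+y)-\varphi(x)-\varphi(y)$ is given by a phase $g$ on $\mathfrak m^{2n}$. Then $\varphi$ is given by a phase on $\mathfrak m^n$.*

*Proof.* The difference between $\varphi$ and the sum of its restrictions to the coordinate axes is given by a phase. So we may assume that $n=1$.

Let $g$ be reduced of degree $j\ge1$, with homogeneous part $g_j$ of degree $j$. The phases
$$g(X,Y)-g(Y,X),\qquad g(X,Y)+g(X+Y,Z)-g(X,Y+Z)-g(Y,Z)$$
define the zero function. By Lemma 4.1, the differentials of their parts of degree $j$ have norm at most $1$.

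Write $\partial_Yg_j(X,0)=bX^{j-1}$. Differentiate the second phase with respect to $Z$ at $Z=0$, and then use the first. Modulo polynomials of norm at most $1$, this gives
$$\partial_Yg_j\equiv b(X+Y)^{j-1}-bY^{j-1},\qquad\partial_Xg_j\equiv b(X+Y)^{j-1}-bX^{j-1}.$$
The phase $f=(pj)^{-1}\tilde bX^j$ has $df=bX^{j-1}dX$. Replace $\varphi$ by $\varphi-e_f$. The part of degree $j$ of the new reduced $g$ has norm at most $1$, so it can be discarded by Lemma 4.1.

By induction we may assume that $\varphi$ is additive on $\mathfrak m$. Being internal, it is then additive on $t^{r_i}\mathfrak o_i$ for some $r_i$ with $\lim r_i/m_i=0$. Hence $\varphi(x)=\psi(\xi x)$ on $\mathfrak m$. ∎

**Proposition 4.4.** *Let $*$ be a formal group law over $K$ of norm at most $1$, and let $r>0$. Every internal linear character $\lambda$ of $(\pi^r\mathcal O^n,*)$ is given by a phase on $\pi^r\mathfrak m^n$.*

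*Proof.* The character vanishes on $\pi^C\mathcal O^n$ for some $C$, so it suffices to pass from $2r$ to $r$. We have $x+y=x*y*z(x,y)$, where $z$ has norm at most $1$ and order at least $2$. Thus
$$\lambda(x+y)-\lambda(x)-\lambda(y)=\lambda(z(x,y)),$$
and the right-hand side is given by a phase on $\pi^r\mathfrak m^{2n}$. Apply Lemma 4.3. ∎

### 4.2. Charts

Let $\mathcal G_i$ be $d$-dimensional formal group laws over $\mathfrak o_i$. They define a law $*$ over $\mathcal O$, whose coefficients we include in $E_0$. Fix a rational $\delta>0$, and put $P=(\pi^\delta\mathcal O^d,*)$ and $P'=(\pi^\delta\mathcal O'^d,*)$. In the $N=dp^l$ coordinates $x^{(l)}$, the operation $*$ is again a formal group law over $E_0$ of norm at most $1$.

A *disc* is a series $\eta$ with values in the coordinates of some depth $l$, such that $\eta(0)=0$ and $\|\eta\|<1$. It is a disc *in* $H$ if its image $\eta(\mathfrak m^n)$ lies in $H$. Substituting $T=\sum t^jT_j^p$ and taking components raises the depth, without changing the image of $\eta$ or of $\sigma\eta$. Products and commutators of discs, in separate variables, are discs.

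**Definition.** A *chart* is a disc $\gamma$ in $N$ variables, together with a series $y$, such that $y\circ\gamma=T$ and the formal group law $y(\gamma(T)*\gamma(T'))$ has norm at most $1$.

For rational $r>0$, the group $A=\gamma[r]:=\gamma(\pi^r\mathcal O^N)$ is a *chart subgroup*. We write $A^+=\gamma[r-\epsilon]$ and $A^-=\gamma[r+\epsilon]$, for small rational $\epsilon>0$. We write $A\Subset H$ if $A^+\subseteq H$ for some $\epsilon$.

Formally $\gamma\circ y$ is also the identity, so $\gamma[r]$ contains a ball around $0$ and is internal. As $\gamma$ is a homomorphism, $|\det\gamma'|$ is constant on $\mathfrak m^N$. Applying (2.b) to a truncation of $\gamma$ gives
$$\operatorname{vol}\gamma[r]=e^{-Nr}|\det\gamma'(0)|.\tag{4.b}$$

**Definition.** An internal subgroup $H\le P$ is *algebraic* if there is a tuple $g$ of polynomials in some $x^{(l)}$, vanishing at $0$ and including the entries of $\pi^{-\delta}x$, such that $\bar H=\{|g|\le1\}$ is a group and
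$$\{|g|<1\}\subseteq H\subseteq\bar H.$$

Series may be used in place of polynomials, since they can be truncated on $\{|x|\le e^{-\delta}\}$. Intersections of algebraic subgroups are algebraic.

A chart subgroup $\gamma[r]\subseteq P$ is algebraic, with $\bar H=\gamma(\{|T|\le e^{-r}\})$. To see this, take
$$g=\big(\pi^{-\delta}x,\ \pi^{-r}y,\ \pi^{-C}(x^{(l)}-\gamma_0\circ y)\big),$$
where $C$ is large and $\gamma_0$ is a sufficiently long truncation of $\gamma$. The next proposition is an approximate converse.

**Proposition 4.5.** *Let $H$ be algebraic, let $l$ be large enough to define it, and let $\rho_0>1$. There is a chart $(\gamma,y)$ of depth $l$ such that*

1. *$\gamma$ is a disc in $H$;*
2. *$\|y\circ\eta\|\le\rho_0$ for every disc $\eta$ in $H$ of depth $l$;*
3. *$|\det\gamma'(0)|\ge\rho_0^{-1}\operatorname{vol}H$.*

*Proof.* A disc $\eta$ in $\bar H$ has $\|g\circ\eta\|\le1$ and $g(\eta(0))=0$, so it is a disc in $H$. For $h\in K[X_1,\dots,X_N]$ put
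$$\|h\|_H=\sup_\eta\|h\circ\eta\|,$$
where $\eta$ ranges over the discs in $H$.

The seminorms $h\mapsto\|h\circ\eta\|$ are multiplicative and satisfy (2.a). They form a directed family, because discs can be multiplied. So $\|\cdot\|_H$ has the same two properties.

For a suitable $C$, the series $\eta(T)+\pi^CT'$ is a disc in $H$ whenever $\eta$ is. Hence $\|\cdot\|_H$ is a norm, and $\|\partial_jh\|_H\le e^C\|h\|_H$. It extends to an absolute value on $K(X)$ for which $\omega(X/K)\ge e^{-CN}$.

Let $\rho>1$. Apply Lemma 3.2 to this valued field to obtain polynomials $z_1,\dots,z_N$, scaled so that $\|z_j\|_H=1$. Choose a point $a$ in the image of a disc $\eta_0$ in $H$ with $|J_z(a)|\ge\rho^{-1}\|J_z\|_H$.

For a polynomial $h$, the element $J_z^{2|\beta|}D^\beta h$ is a polynomial. This is because the equation $z(X+J_zU)=z(X)+J_z^2T$ has a solution $U\in K[X][[T]]^N$. Therefore
$$|D^\beta h(a)|\le\rho^{(Np+2)|\beta|}\|h\|_H.$$
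Choose $u\in K$ with $|u|=\rho^{-Np-2}$, and put $\gamma_1(T)=\sum_\beta(D^\beta X)(a)\,(uT)^\beta$. Then $\|h\circ\gamma_1\|\le\|h\|_H$ for all $h$, so $\gamma_1$ maps $\mathfrak m^N$ into $\bar H$. Also $z(\gamma_1(T))=z(a)+uT$.

It follows that $\gamma_2=a^{-1}*\gamma_1$ is a disc in $H$, with left inverse $y_2(X)=u^{-1}(z(a*X)-z(a))$. If $\eta$ is a disc in $H$, then $a*\eta$ is a specialization of the disc $\eta_0*\eta$, and so $\|y_2\circ\eta\|\le|u|^{-1}$. This applies in particular to $\eta=\gamma_2(T)*\gamma_2(T')$.

Hence $\gamma(T)=\gamma_2(uT)$ and $y=u^{-1}y_2$ form a chart, and $\|y\circ\eta\|\le|u|^{-2}$ for every disc $\eta$ in $H$.

Finally, let $E$ be a countable closed field containing the coefficients of $g$. By (3.c) and (3.b), there are a point $b\in H$ and a series $\eta$ with image in $\bar H$, such that $\eta(0)=b$ and $|\det\eta'(0)|\ge\rho^{-N^2p}\operatorname{vol}H$. The disc $b^{-1}*\eta$ satisfies the same bound on the determinant. Composing it with $y$ gives
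$$|\det\gamma'(0)|\ge|u|^{2N}\rho^{-N^2p}\operatorname{vol}H.$$
Taking $\rho$ close to $1$ completes the proof. ∎

### 4.3. Transport of Characters

For all large $\sigma$, the image $\sigma\gamma$ of a chart is a chart over $K'$. For $A=\gamma[r]$ we put $\sigma A=(\sigma\gamma)[r]$.

Let $\lambda$ be an internal linear character of $A^+$. By Proposition 4.4, $\lambda\circ\gamma=e_f$ on $\pi^{r-\epsilon}\mathfrak m^N$ for some phase $f$. We define $\sigma\lambda$ on $\sigma A$ by $\sigma\lambda\circ\sigma\gamma=e_{\sigma f}$.

**Lemma 4.6.** *Let $\eta$ be a disc in $A$, and let $A_1\Subset A$ be a chart subgroup. For all large $\sigma$ the following hold.*

1. *$\operatorname{vol}\sigma A=\operatorname{vol}A$.*
2. *$\sigma\eta$ is a disc in $\sigma A$, and $\sigma A_1\subseteq\sigma A$.*
3. *$\sigma\lambda$ is a linear character, and its restriction to $\sigma A_1$ is the character obtained from $\lambda|_{A_1^+}$.*
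4. *If $\lambda$ vanishes on the image of $\eta$, then $\sigma\lambda$ vanishes on the image of $\sigma\eta$.*

*Proof.* Assertion (1) follows from (4.b). Write $\eta$ in the depth of $\gamma$. Then $\eta=\gamma\circ\eta_1$, where $\eta_1=y\circ\eta$ has norm at most $e^{-r}$. Both facts are preserved by $\sigma$. Since $A_1$ lies in the image of a disc in $A$, namely a rescaling of its own chart, this proves (2). Assertions (3) and (4) are now identities of the kind covered by Corollary 4.2. ∎

Applied to commutators of charts, (2) and (4) transport the relations $(A_1^+,A_2^+)\subseteq A$ and $\lambda((A_1^+,A_2^+))=0$ to $\sigma A_1$ and $\sigma A_2$.

We now extend Proposition 3.1 from points to characters.

**Proposition 4.7.** *Let $\gamma$ be a chart defined over a countable field $E$. Let $r,\epsilon>0$ be rational, and put $r_j=(1+j/2)r$. Let $X$ be a non-empty internal set of linear characters of $\gamma[r]$ which agree on $\gamma[r_j]$. For each $\mu\in X$, let $L_\mu\supseteq E$ be a countable field large enough to define the transport of $\mu$.*

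*The following holds for all large $\sigma$. Let $X'$ be an internal set of linear characters of $\sigma\gamma[r+\epsilon]$. Suppose that $X'$ contains $\tau\mu$ for every $\mu\in X$ and every embedding $\tau$ of $L_\mu$ which agrees with $\sigma$ on $E$. Then*
$$\langle\#X'\rangle\ge e^{-jN\epsilon}\langle\#X\rangle.$$

*Proof.* We are free to enlarge $E$ and the $L_\mu$. If $j=0$, then $X=\{\mu\}$ and $\sigma\mu\in X'$.

We pass from $j$ to $j+1$. Fix $\mu_0\in X$ and assume that $E\supseteq L_{\mu_0}$. As $r_{j+1}<2r_j$, the law on $\gamma[r_j]/\gamma[r_{j+1}]$ is addition of the coordinates $T$. For $\xi\in K^N$ put
$$X_\xi=\{\mu\in X\mid\mu-\mu_0=\psi(\xi\cdot T)\text{ on }\gamma[r_j]\}.$$
Each $\mu$ lies in $X_\xi$ for all $\xi$ in a ball of volume $e^{Nr_j}$, and for no other $\xi$. Pigeonholing gives an internal set $\Xi$ on which $\langle\#X_\xi\rangle$ is a constant $w$, with
$$\langle\#X\rangle=w\,e^{-Nr_j}\operatorname{vol}\Xi.$$
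For $\xi'\in K'^N$ define $X'_{\xi'}$ in the same way, using $\sigma\mu_0$ and $\sigma\gamma[r_j+\epsilon]$.

Choose $\xi\in\Xi$ as in Proposition 3.1. By Corollary 4.2, we can enlarge $L_\mu$, for each $\mu\in X_\xi$, so that
$$\tau\mu-\tau\mu_0=\psi(\tau\xi\cdot T)\quad\text{on }\tau\gamma[r_j+\epsilon]$$
for every embedding $\tau$ of $L_\mu$.

Apply the induction hypothesis to $X_\xi$ and $E(\xi)$. It gives a countable field $L\supseteq E(\xi)$ such that $\langle\#X'_{\sigma_1\xi}\rangle\ge e^{-jN\epsilon}w$ for every embedding $\sigma_1$ of $L$ which agrees with $\sigma$ on $E$.

Let $0<w'<e^{-jN\epsilon}w$. Consider the $\xi'$ in a large fixed ball for which $\#X'_{\xi'}\ge(w')^{m_i\log q_i'}$. They form an internal set which contains all these points $\sigma_1\xi$. By Proposition 3.1, its volume is at least $\operatorname{vol}\Xi$.

Each member of $X'$ lies in $X'_{\xi'}$ for a set of $\xi'$ of volume at most $e^{N(r_j+\epsilon)}$. Hence $\langle\#X'\rangle\ge w'e^{-N(r_j+\epsilon)}\operatorname{vol}\Xi$, which proves the claim. ∎

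## 5. Construction of Irreducible Characters

We now construct irreducible characters over the larger field from those over the smaller one. We treat separately the cases where the level tends to infinity and where it stays bounded.

### 5.1. Characters of Large Level

A *flag of length $c\ge1$* consists of algebraic subgroups
$$H=H_1\supseteq H_2\supseteq\dots\supseteq H_{c+1}=A,\qquad(H,H_j)\subseteq H_{j+1}\quad(j\le c),$$
together with an $H$-invariant internal linear character $\lambda$ of $A$. Put
$$W(H,\lambda)=\big\langle|P:H|^{-1-s}\zeta_H(\lambda)\big\rangle.$$

**Proposition 5.1.** *For every flag and every chart subgroup $A_0\Subset A$, we have*
$$\big\langle Z_{P'}(\sigma A_0,\sigma\lambda)\big\rangle\ge W(H,\lambda)\qquad\text{for all large }\sigma.$$

We call a flag a *chart flag* if the $H_j$ are chart subgroups of a common depth and, for all small $\epsilon$,
$$H^+\subseteq P,\qquad H_{j+1}^+\subseteq H_j^-,\qquad(H^+,H_j^+)\subseteq H_{j+1}^-,$$
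and $\lambda$ is the restriction of an $H^+$-invariant linear character of $A^+$.

**Lemma 5.2.** *Given a flag, a chart subgroup $A_0\Subset A$ and $\rho>1$, there is a chart flag of the same length, with the restricted character, such that*
$$\tilde H_j\Subset H_j,\qquad A_0\Subset\tilde A,\qquad W(\tilde H,\lambda)\ge\rho^{-1}W(H,\lambda).$$

*Proof.* Fix a large common depth. Let $\kappa>0$ be a small rational number. Choose charts $(\gamma_j,y_j)$ for the $H_j$ by Proposition 4.5, with $\rho_0=e^{\kappa/2}$. Put $\tilde H_j=\gamma_j[(c+j)\kappa]$.

The series $\gamma_{j+1}$ is a disc in $H_j$. The commutator $(\gamma_1(T),\gamma_j(T'))$ is a disc in $H_{j+1}$ which vanishes when $T=0$ or $T'=0$. Therefore
$$|y_j(\gamma_{j+1}(T))|\le e^{\kappa/2}|T|,\qquad\big|y_{j+1}\big((\gamma_1(T),\gamma_j(T'))\big)\big|\le e^{\kappa/2}|T||T'|.$$
Since $\gamma_j\circ y_j$ is formally the identity, these bounds give the inclusions required of a chart flag.

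For small $\epsilon$, the group $A_0^+$ lies in the image of a polydisc of radius less than $1$ under a fixed disc in $A$. The same argument then gives $A_0\Subset\tilde A$ once $\kappa$ is small.

Finally, $\operatorname{vol}\tilde H\to\operatorname{vol}H$ as $\kappa\to0$. The inequality for $W$ follows from Lemma 2.1(1). ∎

**Lemma 5.3.** *In a chart flag, the subgroup $H_c^\perp$ is algebraic.*

*Proof.* Let $T$ and $T'$ be the chart coordinates of $h\in H^+$ and $b\in H_c^+$. Scale $T'$ so that $H_c$ corresponds to $\mathcal O^N$. By Proposition 4.4, after decreasing $\epsilon$, we have $\lambda((h,b))=e_f(T,T')$ for a phase $f$. We may assume that $f(T,0)=f(0,T')=0$.

Regard $f(\tilde T,T')$ as a phase in $T'$ and reduce it. Its coefficients $b_\alpha(h)$ are series in the components of $h$, and they vanish at the identity.

By Lemma 4.1, the set $\{h\in\bar H\mid|b_\alpha(h)|\le1\text{ for all }\alpha\}$ is the annihilator in $\bar H$ of $\{|T'|<1\}$. It is thus a group containing $H_c^\perp$. If $h\in H$ and all $|b_\alpha(h)|<1$, then $h\in H_c^\perp$ by (4.a). ∎

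*Proof of Proposition 5.1.* We use induction on $c$. By Lemma 5.2 we may assume that we have a chart flag.

*The case $c=1$.* Put $R=H^\perp$. By Lemma 2.1(5),
$$\zeta_H(\lambda)=|R:A|\,|H:R|^{-s/2}.\tag{5.a}$$
By Lemma 4.6, the group $\sigma H^-$ contains $\sigma A$, has its commutators in $\sigma A$, and fixes $\sigma\lambda$. So the formula (5.a) also holds for $\sigma H^-$, with $R'=(\sigma H^-)^\perp$ in place of $R$.

The subgroup $R\cap H^-$ is algebraic by Lemma 5.3, and its volume is at least $e^{-N\epsilon}\operatorname{vol}R$. If $R_0\Subset R\cap H^-$ is a chart subgroup, then $\lambda((H,R_0^+))=0$, and so $\sigma R_0\subseteq R'$ for all large $\sigma$. Proposition 4.5 now gives $\operatorname{vol}R'\ge e^{-N\epsilon}\operatorname{vol}R$.

By Lemma 2.1(2) and (3),
$$Z_{P'}(\sigma A_0,\sigma\lambda)\ge|P':\sigma H^-|^{-1-s}\,|R':\sigma A|\,|\sigma H^-:R'|^{-s/2}.$$
Comparing volumes and letting $\epsilon\to0$ proves this case.

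*The case $c\ge2$.* The quotient $H/H_c^\perp$ embeds in the group of linear characters of $H_c$, so it is abelian. Hence $H_c\cap H_c^\perp$ contains $(H,H_{c-1})$, and it also contains $A$. By Lemma 5.3, replacing $H_c$ with $H_c\cap H_c^\perp$ gives a flag. Applying Lemma 5.2 once more, we may assume that we have a chart flag in which $B=H_c$ satisfies $(B,B)\subseteq\ker\lambda$.

Every extension $\mu$ of $\lambda$ to $B$ has stabilizer $I=B^\perp\supseteq B$. By Lemma 5.3, the groups $I\cap H_j$, for $j\le c$, together with $\mu$ form a flag of length $c-1$. Lemma 2.1(4) gives
$$|P:H|^{-1-s}\zeta_H(\lambda)=\sum_\mu|P:I|^{-1-s}\zeta_I(\mu).$$
By pigeonholing, there is an internal set $X$ of extensions on which $W(I,\mu)$ is a constant $w$, with $W(H,\lambda)=w\langle\#X\rangle$.

Fix a small $\epsilon$, so that $A_0\Subset B^-\Subset B$. Let $E$ be a countable field which determines the transports of $B^-$, $A_0$ and $\lambda$. By the induction hypothesis and Lemma 4.6, each $\mu\in X$ has a countable field $L_\mu\supseteq E$ with the following property. For every embedding $\tau$ of $L_\mu$, the character $\tau\mu$ extends the character $\tau\lambda$ of $\tau A_0$, and
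$$\langle Z_{P'}(\tau B^-,\tau\mu)\rangle\ge w.$$

Let $0<w'<w$. Let $X'$ be the internal set of linear extensions $\mu'$ of $\sigma\lambda$ from $\sigma A_0$ to $\sigma B^-$ which satisfy
$$Z_{P'}(\sigma B^-,\mu')\ge(w')^{m_i\log q_i'}.$$
The members of $X$ agree on $A$, so Proposition 4.7 applies, with $j$ independent of $\epsilon$. Together with Lemma 2.1(3) it gives, for all large $\sigma$,
$$\langle Z_{P'}(\sigma A_0,\sigma\lambda)\rangle\ge w'\langle\#X'\rangle\ge w'e^{-jN\epsilon}\langle\#X\rangle.$$
Let $w'\to w$ and $\epsilon\to0$. ∎

*Proof of Theorem 3.* Suppose that the inequality fails for a sequence of data with $m_i\to\infty$. Increase each $m_i$ by $o(m_i)$ to meet the divisibility condition of Section 2.2. Then
$$\big\langle\zeta_{\mathcal G_i(t\mathfrak o_i)/\mathcal G_i(t^{m_i}\mathfrak o_i)}(s)\big\rangle\ge e^\varepsilon\big\langle\zeta_{\mathcal G_i(t\mathfrak o_i')/\mathcal G_i(t^{2m_i}\mathfrak o_i')}(s)\big\rangle.$$

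Take $\delta=1/(c+1)$. Apply Proposition 5.1 to the flag $H_j=\pi^{j\delta}\mathcal O^d$ with the trivial character, to $A_0=\pi^2\mathcal O^d$, and to the inclusion $\sigma$. We obtain
$$\big\langle\zeta_{P'/\pi^2\mathcal O'^d}(s)\big\rangle\ge\big\langle\zeta_{P/\pi\mathcal O^d}(s)\big\rangle.$$
The indices of $P$ in $\mathcal G_i(t\mathfrak o_i)$ and of $P'$ in $\mathcal G_i(t\mathfrak o_i')$ both have bracket $e^{d\delta}$. By Lemma 2.1, $\varepsilon\le(2+s)d\delta$, which is false for large $c$. ∎

### 5.2. Characters of Bounded Level

Here the level is fixed and $q$ tends to infinity. We begin with a known estimate for reductive groups; compare [2, Section 3].

Fix a root datum, and let $\mathbf L$ be a connected reductive $\mathbb F_q$-group with this absolute root datum. Put
$$\xi(q)=\sum_{\mathbf M}q^{\dim Z(\mathbf M)-s(\dim\mathbf L-\dim\mathbf M)/2},$$
where $\mathbf M$ ranges over the proper standard Levi subgroups of the split form.

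**Lemma 5.4.** *All but $O(q^{\dim Z(\mathbf L)})$ of the irreducible characters of $\mathbf L(\mathbb F_q)$ together contribute $O(\xi(q))$ to its zeta function. If $\mathbf L$ is split and $q$ is large, then $\zeta_{\mathbf L(\mathbb F_q)}(s)\gg q^{\dim Z(\mathbf L)}$ and $\zeta_{\mathbf L(\mathbb F_q)}(s)-1\gg\xi(q)$.*

*Proof.* The irreducible characters are partitioned into Lusztig series, indexed by the rational semisimple classes $x$ of the dual group. Each series has $O(1)$ members, and their degrees are $\gg q^{(\dim\mathbf L-\dim C(x))/2}$ [6, Chapter 13].

Let $\mathbf M$ be dual to the smallest Levi subgroup which contains $C(x)^\circ$. A given $\mathbf M$ arises from $O(q^{\dim Z(\mathbf M)})$ classes. This gives the upper bound.

If $\mathbf L$ is split, induce parabolically the characters of the torus $(\mathbf M/(\mathbf M,\mathbf M))(\mathbb F_q)$. An irreducible character occurs in boundedly many of these induced characters. This gives the lower bounds. ∎

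**Proposition 5.5.** *Let $m\ge2$. Let $\mathbf G_i$ be simply connected groups of type $\Phi$ over $\mathbb F_{q_i}$, where $q_i\to\infty$ through powers of $p$. Put $Q_i=q_i^{i!}$. Then*
$$\lim\log_{q_i}z_m(\mathbf G_i,q_i,s)\le\lim\log_{Q_i}z_m(\mathbf G_\Phi,Q_i,s).$$

*Proof.* We repeat the previous argument in a simpler setting. In this proof, $K$ and $K'$ are the ultraproducts of the $\mathbb F_{q_i}$ and of the $\mathbb F_{Q_i}$. We put $\langle z\rangle=\lim z_i^{1/\log q_i}$, with $Q_i$ in place of $q_i$ over $K'$. The field $K'$ contains an algebraic closure $\bar K$ of $K$. Countable subfields now mean algebraically closed subfields of $\bar K$, and an embedding is any homomorphism from such a field to $K'$.

*Step 1. Proposition 3.1 holds with $\langle\#X\rangle$ in place of $\operatorname{vol}X$.* A variety of dimension $n$ has $O(q_i^n)$ rational points. By saturation there is a point $a\in X$ whose transcendence degree over $E$ is at least $\log\langle\#X\rangle$.

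For a tuple $b$ from $L$, let $U$ be a dense open subset, defined over $E$, of the locus of $(a,b)$. It is absolutely irreducible. By the Lang–Weil estimate and the theorem on dimensions of fibres, the projection $Y$ of $\sigma U(K')$ satisfies $\langle\#Y\rangle\ge e^{\operatorname{trdeg}(a/E)}$. Conclude by saturation, as before.

*Step 2. Phases.* Define phases using $C=W$, $\Psi=\phi^{-1}$, $\psi=\operatorname{Tr}$ and Teichmüller lifts. We claim that a reduced phase which defines the zero function on $K^n$, or on $K'^n$, is zero. Indeed,
$$e_f(x)=\sum_{j,\alpha}\phi^j(\beta_\alpha)[x]^{p^j\alpha}.$$
Fix $\alpha$ with $\nu(\alpha)=0$, and average this expression against $[x]^{-\alpha}$ over $(\mathbb F_q^\times)^n$. When $q$ is large compared with $\deg f$, the result is $\sum_jp^{-1-j}\phi^{-j}[b_{p^j\alpha}]$. It vanishes only if all the $b_{p^j\alpha}$ do.

Consequently embeddings preserve identities between phases, and the proof of Lemma 4.3 applies with its congruences replaced by equalities.

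Let $\mathbf B$ be a connected unipotent $K$-group. Choose a normal subgroup $\mathbf B_1$, connected and of codimension one, and a section $\iota$ of $\mathbf B\to\mathbf B/\mathbf B_1\cong\mathbb G_a$ with $\iota(0)=1$. For an internal linear character $\mu$ of $\mathbf B(K)$, the coboundary of $\mu\circ\iota$ is the composite of $\mu$ with a morphism into $\mathbf B_1$. By induction on the dimension and Lemma 4.3, $\mu$ is given by a unique reduced phase in the resulting coordinates. By saturation, the degrees of these phases are bounded.

The coefficients of $f^{\rm red}$ are $p$-power roots of polynomials in those of $f$. Hence stabilizers of linear characters, and annihilators $\mathbf B^\perp$, are the groups of points of algebraic $K$-subgroups. Their formation commutes with embeddings.

*Step 3. The induction.* Let $\mathbf H$ be a linear algebraic $K$-group, $\mathbf A$ a connected unipotent normal subgroup, and $\lambda$ an invariant internal linear character of $\mathbf A(K)$. We claim that, for all large $\sigma$,
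$$\langle\zeta_{\sigma\mathbf H(K')}(\sigma\lambda)\rangle\ge\langle\zeta_{\mathbf H(K)}(\lambda)\rangle.\tag{5.b}$$
We use induction on $\dim\mathbf H/\mathbf A$. By Lemma 2.1 we may assume that $\mathbf H$ is connected.

Suppose first that there is a connected unipotent normal $K$-subgroup $\mathbf B\supsetneq\mathbf A$ such that $(\mathbf B,\mathbf B)\subseteq\mathbf A$ and $\lambda$ vanishes on the commutators in $\mathbf B(K)$. Apply Lemma 2.1(4) on both sides of (5.b), and pigeonhole the sum on the right. By induction, the term of $\tau\mu$ has bracket at least that of the term of $\mu$, for all large $\tau$. Step 1, applied to the coefficient vectors of the phases, supplies the required number of distinct $\tau\mu$. This proves (5.b) in this case.

Suppose that there is no such $\mathbf B$, and let $\mathbf U$ be the unipotent radical of $\mathbf H$. Then $\mathbf U/\mathbf A$ is commutative. Otherwise, let $\mathbf B/\mathbf A$ be the last non-trivial term of its lower central series. The annihilator $\mathbf B^\perp\subseteq\mathbf U$ contains $\mathbf A$ and $(\mathbf U,\mathbf U)$, hence contains $\mathbf B$, contrary to our assumption. The assumption also forces $(\mathbf U^\perp)^\circ=\mathbf A$.

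By Lemma 2.1(5), boundedly many irreducible characters $\theta$ of $\mathbf U(K)$ lie above $\lambda$, and they satisfy $\langle\theta(1)\rangle=e^{\dim(\mathbf U/\mathbf A)/2}$.

Put $\mathbf L=\mathbf H/\mathbf U$. The stabilizer of $\theta$ maps onto a subgroup $L_1$ of bounded index in $\mathbf L(\mathbb F_q)$. Let $\tilde{\mathbf L}$ be the simply connected cover of $(\mathbf L,\mathbf L)$. For large $q$, the group $\tilde{\mathbf L}(\mathbb F_q)$ is a product of quasisimple groups with trivial Schur multiplier [20]. It maps into $L_1$, with kernel and index prime to $p$. So $H^2(L_1,\mathbb C^\times)$ has no $p$-torsion.

The obstruction to extending the character $\theta$ of a $p$-group has $p$-power order. Hence $\theta$ extends to its stabilizer, and Gallagher's theorem [9, Corollary 6.17] gives
$$\langle\zeta_{\mathbf H(K)}(\lambda)\rangle=e^{-s\dim(\mathbf U/\mathbf A)/2}\,\langle\zeta_{\mathbf L(K)}(s)\rangle.$$
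The same formula holds for $\sigma\mathbf H$. The group $\sigma\mathbf L$ is split, since it is defined over an algebraically closed subfield of $K'$. So (5.b) follows from Lemma 5.4.

*Step 4.* Let $\mathbf H$ be the algebraic $K$-group defined by the groups $\mathbf G_i(\mathbb F_{q_i}[t]/t^m)$, and let $\mathbf B$ be the kernel of reduction modulo $t^{m-1}$. Then $z_m$ is the sum in Lemma 2.1(4), with $\mathbf A=1$, restricted to $\mu\ne0$. Since $\mu\ne0$ implies $\tau\mu\ne0$, the first argument of Step 3 applies to this sum. Take $\sigma$ to be the inclusion, and note that $\mathbf G_i$ splits over $\mathbb F_{Q_i}$ for $i\ge3$. ∎

## 6. The Abscissa of Convergence

Let $\mathbf G$ be a smooth group of dimension $d$ over $F=\mathbb F_q((t))$. Suitably rescaled local coordinates at the identity give a formal group law $\mathcal G$ over $\mathfrak o$, such that $\mathcal G(t\mathfrak o')$ is a compact open subgroup of $\mathbf G(F')$ for every finite extension $F'/F$. The last ingredient we need is a lower bound for the degree of a character in terms of its level.

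**Lemma 6.1.**

1. *If $\mathbf G$ is as in Theorem 2, there is $b>0$ such that the irreducible characters of $\mathcal G(t\mathfrak o)$ of large level $m$ have degree at least $q^{bm}$.*
2. *Simply connected semisimple groups satisfy the hypothesis of Theorem 2.*
3. *There is $b=b(\Phi,p)>0$ such that the following holds, except for finitely many pairs $(q,m)$. For every simply connected $\mathbb F_q$-group $\mathbf G$ of type $\Phi$, the irreducible characters of $\mathbf G(\mathbb F_q[[t]])$ of level $m\ge1$ have degree at least $q^{bm}$.*

*Proof.* (1) Put $j=\lfloor m/2\rfloor$. A character of level $m$ lies above a character of the abelian group $\mathcal G(t^{m-j}\mathfrak o)/\mathcal G(t^m\mathfrak o)$ given by a primitive vector $\xi\in\mathfrak o^d$. Its degree is at least the index of the stabilizer. This index is the reciprocal of the measure of
$$\{x\in\mathfrak o^d\mid\operatorname{Ad}^*(tx)\xi\equiv\xi\pmod{t^j}\}.$$

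The Taylor coefficients of $\operatorname{Ad}^*-1$ have no common kernel, and finitely many of them already have this property. So there is a constant $C$, independent of $\xi$, such that some entry of $\operatorname{Ad}^*(tx)\xi-\xi$ has a coefficient of valuation at most $C$. Its coefficients of least valuation then occur in degree at most $C$.

We now use the usual small ball estimate, as in [7, Section 2]. After a substitution $x_i\mapsto x_i+x_d^{e_i}$ for $i<d$, Weierstrass preparation writes this entry as a product of three factors: a divisor of $t^C$, a unit, and a monic polynomial in $x_d$ of degree at most $D=D(C,d)$. The measure above is therefore at most $Dq^{-(j-C)/D}$ for $j\ge C$. This proves (1).

(2) Over an algebraic closure, an invariant linear form vanishes on the root spaces. The submodule which they generate contains the coroot vectors $h_\alpha$. These span the Lie algebra of the maximal torus, because the group is simply connected.

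(3) For groups defined over $\mathbb F_q$, the constant $C$ depends only on $\Phi$ and $p$. So (1) holds uniformly for large $m$.

For bounded $m\ge2$, the character lies above a non-zero vector of $\mathfrak g^*(\mathbb F_q)$. The stabilizer of this vector is a proper algebraic subgroup of bounded degree, and so has index $\gg q$.

For $m=1$, the bounds of Landazuri and Seitz [11] show that every non-trivial irreducible character of $\mathbf G(\mathbb F_q)$ has
$$\chi(1)\gg q^{h/2},\tag{6.a}$$
where $h=|\Phi|/\operatorname{rk}\Phi$ is the Coxeter number. ∎

*Proof of Theorem 2.* There are at most $q^{dm}$ characters of level $m$, so Lemma 6.1(1) shows that the abscissa is finite, over $F$ and likewise over $F'$.

Let $s'>s>\alpha(P')$. By Theorem 3, for every $\varepsilon>0$ the characters of level $m$ contribute $O(q^{\varepsilon m})$ to $\zeta_{\mathcal G(t\mathfrak o)}(s)$. At $s'$ they therefore contribute $O(q^{(\varepsilon-b(s'-s))m})$. For small $\varepsilon$, the sum over $m$ converges. ∎

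*Proof of Theorem 1.* By Lemma 6.1(3), $z_m(\mathbf G_\Phi,q,s)=O(q^{(d-bs)m})$ as $q\to\infty$. Hence $\alpha_{\Phi,p}\le(d+1)/b$.

Let $\Gamma$ be an $S$-arithmetic group with the CSP. Its finite-dimensional complex representations have finite image, by superrigidity [14, Chapter VIII]. By strong approximation, its profinite completion is commensurable with a compact open subgroup of $\mathbf G(\mathbb A_k^S)$; compare [12, Sections 3 and 4].

It thus suffices to consider a product $\prod_{v\notin S}P_v$ of compact open subgroups. Its zeta function converges at $s$ if and only if
$$\sum_{v\notin S}\big(\zeta_{P_v}(s)-1\big)<\infty.\tag{6.b}$$
A reductive group scheme over $\mathbb F_q[[t]]$ is the base change of its special fibre. So for all but finitely many $v$ we have $P_v\cong\mathbf G_v(\mathbb F_{q_v}[[t]])$, where $\mathbf G_v$ is a simply connected $\mathbb F_{q_v}$-group of type $\Phi$. We call these places *good*.

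*Convergence.* Let $s'>s>\alpha_{\Phi,p}$. We prove (6.b) at $s'$.

Fix a place $v$, and let $\mathcal G$ be a formal group law for $\mathbf G$ over $k_v$, as above. Choose a finite separable splitting field $F_1/k_v$, and let $F'/F_1$ be unramified, with $n=[F':k_v]$. The different of $F'/k_v$ is bounded independently of $n$.

After rescaling $\mathcal G$, we have $\mathcal G(t\mathfrak o')\subseteq\mathbf G_\Phi(\mathfrak o')$. Moreover, $\mathcal G(t^j\mathfrak o')$ contains the kernel of reduction modulo $t^{j+C}$, where $C$ is independent of $j$ and $n$. By (1.a), for fixed $m$ the zeta function of $\mathbf G_\Phi(\mathfrak o'/t^{3m+C})$ at $s$ tends to $1$ as $n\to\infty$. Theorem 3 and Lemma 2.1 then give
$$\zeta_{\mathcal G(t\mathfrak o)/\mathcal G(t^m\mathfrak o)}(s)\le q_v^{\varepsilon m+C'}\qquad(m\ge m_0).\tag{6.c}$$
As in the proof of Theorem 2, it follows that $\zeta_{P_v}(s')<\infty$ for every $v$.

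At the good places we take $\mathcal G$ over $\mathbb F_{q_v}$ and $F_1/k_v$ unramified. Then $m_0$ and $C'$ do not depend on $v$. Choose $\varepsilon<b(s'-s)$. By (6.c) and Lemmas 2.1(1) and 6.1(3), there is an $m_1$ such that
$$\sum_{m\ge m_1}z_m(\mathbf G_v,q_v,s')\le q_v^{-2}\qquad\text{for all good }v.$$

For $2\le m<m_1$, Proposition 5.5 and (1.a) give $z_m(\mathbf G_v,q_v,s)\le q_v^{-1+o(1)}$.

For $m=1$, Lemma 5.4 and (1.a) give $\xi(q)=O(q^{-1})$. The term of $\xi$ given by the maximal torus is $q^{(1-sh/2)\operatorname{rk}\Phi}$, so $sh/2>1$. By Lemma 5.4 and (6.a),
$$z_1(\mathbf G_v,q_v,s)\ll\xi(q_v)+q_v^{-sh/2}\ll q_v^{-1}.$$

By Lemma 6.1(3), we now have $z_m(\mathbf G_v,q_v,s')\le q_v^{-1-b(s'-s)+o(1)}$ for all $m<m_1$. Since $\sum_vq_v^{-1-\epsilon}$ converges for every $\epsilon>0$, this proves (6.b) at $s'$.

*Divergence.* Let $0\le s<s_1<\alpha_{\Phi,p}$. For some $m$, we have $z_m(\mathbf G_\Phi,q,s_1)\ge q^{-1}$ along a sequence $q_i\to\infty$. By Lemma 6.1(3),
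$$z_m(\mathbf G_\Phi,q_i,s)\ge q_i^{-1+b(s_1-s)}\qquad\text{for large }i.$$
Put $Q_i=q_i^{i!}$. We claim that, for some $\epsilon>0$,
$$z_m(\mathbf G_\Phi,Q_i,s)\ge Q_i^{-1+\epsilon}\qquad\text{for infinitely many }i.\tag{6.d}$$

For $m\ge2$, this is Proposition 5.5. Let $m=1$. By Lemma 5.4 and (6.a), either some term of $\xi$ has exponent greater than $-1$, or $sh/2<1$. In the second case the term given by the torus has positive exponent. In both cases (6.d) follows from the lower bound in Lemma 5.4.

Let $k_1/k$ be a finite Galois extension which splits $\mathbf G$. For large $i$, the field $\mathbb F_{Q_i}$ contains the constant field of $k_1$. By the prime number theorem for function fields, $k_1$ has $\gg Q_i/\log Q_i$ places with residue field $\mathbb F_{Q_i}$. All but $O(Q_i^{1/2})$ of them have local degree $1$ over $k$.

Hence there are $\gg Q_i/\log Q_i$ good places $v$ with $P_v\cong\mathbf G_\Phi(\mathbb F_{Q_i}[[t]])$. By (6.d), the sum in (6.b) diverges. ∎

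*Proof of the Corollary.* By the arithmeticity theorem of Margulis and Venkataramana ([14, Chapter IX] and [22]; see also the introduction of [15]), the $\mathbf H_j$ have a common absolute root system $\Phi$ and the $F_j$ have a common characteristic $p$. Moreover, every irreducible lattice in $H$ is abstractly commensurable with an $S$-arithmetic group of type $\Phi$ in characteristic $p$. If it has the CSP, its abscissa is $\alpha_{\Phi,p}$ by Theorem 1. ∎

## References

[1] N. Avni, B. Klopsch, U. Onn and C. Voll, *Representation zeta functions of compact $p$-adic analytic groups and arithmetic groups*, Duke Math. J. 162 (2013).

[2] N. Avni, B. Klopsch, U. Onn and C. Voll, *Arithmetic groups, base change, and representation growth*, Geom. Funct. Anal. 26 (2016).

[3] N. Bourbaki, *Algèbre commutative*, Chapitre IX, Masson, 1983.

[4] M. Boyarchenko, *Characters of unipotent groups over finite fields*, Selecta Math. 16 (2010).

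[5] E. Canton, *Berkovich log discrepancies in positive characteristic*, arXiv:1711.03002.

[6] F. Digne and J. Michel, *Representations of Finite Groups of Lie Type*, Cambridge University Press, 1991.

[7] I. Glazer and Y. I. Hendel, *A lower bound on the analytic log-canonical threshold over local fields of positive characteristic*, arXiv:2511.01270.

[8] E. Hrushovski, *On pseudo-finite dimensions*, Notre Dame J. Form. Log. 54 (2013).

[9] I. M. Isaacs, *Character Theory of Finite Groups*, Academic Press, 1976.

[10] A. Jaikin-Zapirain, *Zeta function of representations of compact $p$-adic analytic groups*, J. Amer. Math. Soc. 19 (2006).

[11] V. Landazuri and G. M. Seitz, *On the minimal degrees of projective representations of the finite Chevalley groups*, J. Algebra 32 (1974).

[12] M. Larsen and A. Lubotzky, *Representation growth of linear groups*, J. Eur. Math. Soc. 10 (2008).

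[13] M. Lazard, *Sur les groupes de Lie formels à un paramètre*, Bull. Soc. Math. France 83 (1955).

[14] G. A. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[15] U. Onn, A. Prasad and P. Singla, *Representation zeta functions of groups of type $A_2$ in positive characteristic*, arXiv:2308.07073.

[16] G. Prasad and A. S. Rapinchuk, *Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre*, arXiv:0809.1622.

[17] M. S. Raghunathan, *On the congruence subgroup problem*, Publ. Math. IHÉS 46 (1976); *II*, Invent. Math. 85 (1986).

[18] C. Schoeller, *Groupes affines, commutatifs, unipotents sur un corps non parfait*, Bull. Soc. Math. France 100 (1972).

[19] S. Shechter, *Characters of the norm-one units of local division algebras of prime degree*, J. Algebra 474 (2017).

[20] R. Steinberg, *Generators, relations and coverings of algebraic groups, II*, J. Algebra 71 (1981).

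[21] M. Temkin, *Metrization of differential pluriforms on Berkovich analytic spaces*, arXiv:1410.3079.

[22] T. N. Venkataramana, *On superrigidity and arithmeticity of lattices in semisimple groups over local fields of arbitrary characteristic*, Invent. Math. 92 (1988).
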